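\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\a{{\mathfrak{a}}} \def\O{{\mathcal{O}}} \def\F{{\mathcal{F}}}
\def\G{{\mathcal{G}}} \def\E{{\mathcal{E}}} \def\T{{\mathcal{T}}}
\def\A{{\mathcal{A}}} \def\LL{{\mathcal{L}}} \def\M{{\mathcal{M}}}
\def\Z{{\mathbb{Z}}} \def\Q{{\mathbb{Q}}} \def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}} \def\PP{{\mathbb{P}}}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym} \DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\lct}{lct}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{cl}{Claim}

\title{On the index of Gorenstein Fano varieties}
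\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14B05, 13A02}

\begin{document}

\begin{abstract}
We prove that the Fano index of an $n$-dimensional complex Fano variety with Gorenstein canonical singularities is at most the $n$-th term of the sequence $2, 6, 42, 1806, \dots$. The bound is optimal in every dimension and confirms a conjecture of C.~Wang. Nothing is assumed about the Picard number or about $\Q$-factoriality. The result comes from an estimate for the a-invariant of a Gorenstein graded ring with rational singularities. The same estimate gives the optimal index bound for klt log Fano pairs with standard coefficients and given Cartier index, and it determines the gaps in their Fano spectrum just below $1, 1/2, 1/3, \dots$.
\end{abstract}

\maketitle

\section*{Introduction}
The Fano index is one of the first invariants by which Fano varieties are classified. For a Fano variety $X$, it is the largest integer $q$ such that $-K_X \sim_{\Q} qH$ for a Weil divisor $H$. If $X$ is smooth of dimension $n$, then $q \le n+1$ by Kobayashi and Ochiai \cite{KO}. If $X$ has canonical singularities, then $q$ is still bounded in terms of $n$ by Birkar's theorem \cite{Bi}, but it can be doubly exponential in $n$, and the boundedness theorem does not give its maximum.

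Define integers by $u_0=1$ and $u_k=u_{k-1}(u_{k-1}+1)$, so that $u_1, u_2, u_3, u_4$ are $2,6,42,1806$. The weighted projective space
$$\PP\left(\frac{u_n}{u_0+1}, \dots, \frac{u_n}{u_{n-1}+1}, 1\right)$$
is Gorenstein and has Fano index $u_n$. By the work of Nill \cite{Ni}, no Gorenstein weighted projective space of dimension $n$ has a larger index. Wang \cite{Wan} proposed extremal examples for several classes of singularities, and conjectured in particular that $u_n$ is the maximum for all Fano varieties with Gorenstein canonical singularities. Among related results, Jiang and H.~Liu \cite{JL} found the optimal index bound for canonical Fano threefolds, H.~Liu \cite{Li} found it for canonical $\Q$-factorial toric Fano varieties of Picard number one, and Bie and Yu \cite{BY} obtained sharp volume bounds for Gorenstein Fano fourfolds of Picard number one.

The purpose of this paper is to prove Wang's conjecture for Gorenstein canonical Fano varieties in all dimensions (Theorem \ref{wang}). For weighted projective spaces, bounds of this type rest on the product-sum inequalities
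$$w_1 \cdots w_k \le 1-(w_1+ \dots +w_k)$$
for the normalized weights (see \cite{Av}, \cite{AKN}). We replace the weights by the Harder--Narasimhan slopes of a logarithmic tangent sheaf on a cone over $X$. Such slopes, and the foliations attached to them, have been applied to singular Fano varieties in \cite{LL} and \cite{JL}. The slopes depend on a movable curve class. The main difficulty is to find a single class for which all of their partial sums are small at the same time.

In section $2$, we study algebraic foliations on a projective cone. We bound the degree of a leaf by the inverse of the product of the slopes (Proposition \ref{degree}). We then show that, for any flag of algebraic foliations, there is one movable class on which each member has degree bounded in terms of the degree of its leaves (Proposition \ref{flag}). This is the step that lets us treat an arbitrary Picard number.

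In section $3$, we combine these two results by a minimization argument, and obtain a sharp estimate for the a-invariant of a Gorenstein graded ring with rational singularities (Theorem \ref{main}).

In section $4$, we translate the estimate into geometry. Besides Wang's conjecture, we get its analogue for klt log Fano pairs $(X,B)$ with standard coefficients and arbitrary Cartier index. We also show that if $-(K_X+B) \equiv cL$ for a Cartier divisor $L$ and $c<1$, then $c \le 1-1/u_{n+1}$ (Theorem \ref{pairs}). The existence of some gap here is due to Hacon, McKernan and Xu \cite{HMX}, and ours is the exact one. Finally, we verify Koll\'ar's conjectural gap for log canonical thresholds \cite{Ko1} for a class of homogeneous ideals (Proposition \ref{lct}). We do not prove that conjecture in general.

\section{Preliminaries}
\subsection{Graded rings and log Fano pairs}
We work over $\C$, and use the terminology of \cite{KM} for singularities of pairs. The log discrepancy of a prime divisor $E$ over a pair $(V,D)$ is written $A_{V,D}(E)$. For $\Q$-divisors, $P \sim P'$ means that $P-P'$ is a principal divisor.

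\begin{dfn}\label{graded}
By a \emph{graded ring} we mean a finitely generated normal domain $R=\bigoplus_{j \ge 0}R_j$ with $R_0=\C$ such that the integers $j$ with $R_j \ne 0$ have greatest common divisor one. Thus $\C^*$ acts faithfully on $\Spec R$. A positive integer $N$ is a \emph{period} of $R$ if it is divisible by the order of the stabilizer of every closed point of $\Spec R$ other than the vertex.
\end{dfn}

The order of the stabilizer of a point is the greatest common divisor of the degrees of the homogeneous elements that do not vanish there. It is therefore the least positive degree of a homogeneous unit near the point. When $R$ is Gorenstein, we write $\omega_R \cong R(-a)$, so that $-a$ is the a-invariant of $R$. Recall that a Gorenstein variety has rational singularities if and only if it is klt \cite[Corollary 5.24]{KM}.

\begin{dfn}
A \emph{standard log Fano pair} is a projective klt pair $(X,B)$ of positive dimension such that $-(K_X+B)$ is ample and $B=\sum_i (1-1/m_i)B_i$, where the $B_i$ are distinct prime divisors and the $m_i$ are positive integers. An \emph{orbifold divisor} on $(X,B)$ is a $\Q$-divisor whose coefficient along $B_i$ lies in $\frac{1}{m_i}\Z$ and whose other coefficients are integers.
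\end{dfn}

\begin{lem}\label{demazure}
Let $(X,B)$ be a standard log Fano pair, $H$ an orbifold divisor and $a,N$ positive integers. Suppose that $aH \sim -(K_X+B)$ and that $NH$ is Cartier. Then $R=\bigoplus_{j \ge 0}H^0(X,\lfloor jH \rfloor)$ is a Gorenstein graded ring with rational singularities, $\omega_R \cong R(-a)$, and $N$ is a period of $R$.
\end{lem}
\begin{proof}
Since $aH \sim -(K_X+B)$, the coefficient of $H$ along $B_i$ has denominator exactly $m_i$. By \cite{De} and \cite[Theorem 2.8]{Wat}, the ring $R$ is normal and
$$\omega_R=\bigoplus_{j \in \Z}H^0(X,\lfloor K_X+B+jH \rfloor) \cong R(-a).$$
We have $R_j \ne 0$ for all large $j$, because $H$ is ample. Local equations of $NH$ give homogeneous units of degree $N$ away from the vertex, so $N$ is a period.

The quotient $C=(\Spec R)/\mu_N$ is the ordinary cone over $(X,NH)$. If $B_C$ is the cone over $B$, then $(C,B_C)$ is klt by \cite[Lemma 3.1]{Ko2}. The quotient map has ramification index $m_i$ over the cone over $B_i$ and is unramified along all other divisors. Hence $K_{\Spec R}$ is the pull-back of $K_C+B_C$, and $\Spec R$ is klt by \cite[Proposition 5.20]{KM}. In particular it has rational singularities and is Cohen--Macaulay, so $R$ is Gorenstein.
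\end{proof}

\begin{lem}\label{cone}
Let $R$ be a Gorenstein graded ring of dimension $d \ge 2$ with rational singularities. Write $\omega_R \cong R(-a)$, and let $N$ be a period of $R$. Put $V=\Proj R[z]$, where $\deg z=1$, and let $D \subset V$ be the prime divisor defined by $z=0$.
\begin{enumerate}
\item The pair $(V,D)$ is plt, $L=ND$ is an ample Cartier divisor, and $K_V \sim -(a+1)D$.
\item If $N=ra$ for a positive integer $r$, then $L^d \ge N^2/r$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The action of $\C^*$ on $\Spec R[z]$ is free where $z \ne 0$ and at a general point of $\{z=0\}$. So it is free in codimension one, and $\omega_{R[z]} \cong R[z](-a-1)$ gives $K_V \sim -(a+1)D$. If $g$ is a homogeneous unit of degree $m$ near a point, then $z^m/g$ is a local equation of $mD$. Therefore $L$ is Cartier, and it is ample by construction.

The pair $(\Spec R[z], \{z=0\})$ is plt, since $\Spec R$ is klt. Let $g \in R[z]$ be homogeneous of degree $m>0$, and let $\Sigma=\{g=1\}$. The map $\Sigma \times \C^* \to \{g \neq 0\}$ is \'etale, and $\Sigma \to \Sigma/\mu_m=D_+(g)$ is \'etale in codimension one. Hence $(V,D)$ is plt by \cite[Proposition 5.20]{KM}.

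(2) Let $\mu_m$ be the stabilizer of a general point of an invariant prime divisor of $\Spec R$. It fixes this divisor pointwise, so it acts faithfully on the normal line, and hence on a homogeneous generator of $\omega_R$. Thus $\gcd(m,a)=1$, and $m \mid ra$ gives $m \mid r$. Consequently $rD$ is Cartier at every point of codimension two of $V$, and $rD \cdot D$ is represented by an integral cycle. It follows that $rD^2 \cdot L^{d-2}=rL^d/N^2$ is a positive integer.
\end{proof}

\subsection{Slopes and foliations}\label{slopes}
Let $V$ be a projective klt variety. We fix a small projective $\Q$-factorialization $\widehat{V} \to V$, which exists by \cite{BCHM}, and identify Weil divisors on $V$ and on $\widehat{V}$. A \emph{movable class} is a linear functional $\alpha$ on $N^1(\widehat{V})_{\R}$ that is nonnegative on effective divisors. For a torsion-free sheaf $\E$, put $\deg_{\alpha}\E=c_1(\E) \cdot \alpha$. The slope of $\E \neq 0$ is $\deg_\alpha \E/\rk \E$. Degrees and semistability do not change if we remove a closed subset of codimension at least two, and we do so freely.

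\begin{prop}[\textup{\cite[Section 2 and Theorem 4.2]{GKP}}]\label{GKP}
Let $\alpha$ be a movable class. Every torsion-free sheaf has a Harder--Narasimhan filtration with respect to $\alpha$. The reflexive tensor product of two $\alpha$-semistable sheaves is $\alpha$-semistable.
\end{prop}

Reflexive symmetric powers of semistable sheaves are then semistable too, being direct summands of reflexive tensor powers.

\begin{rmk}\label{list}
Suppose that $\E$ has a filtration with torsion-free semistable quotients. Make a list of their slopes, repeating each slope as many times as the rank of the quotient.

$(1)$ A subsheaf $\G \subset \E$ of rank $k$ has degree at most the sum of $k$ entries of the list. Indeed, each quotient of the induced filtration on $\G$ embeds in the corresponding quotient of $\E$, and we take the slope of the latter as many times as the rank of the former.

$(2)$ If $\E \to \G$ is generically surjective and $\G$ is torsion-free of rank $k$, then $\deg_\alpha \G$ is at least the sum of some $k$ entries of the list. To see this, filter $\G$ by the saturations of the images of the members of the filtration.
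\end{rmk}

A subsheaf $\F \subset T_V$ is \emph{algebraically integrable} if it agrees generically with the relative tangent sheaf of a dominant rational map $\varphi\colon V \dashrightarrow S$. We always choose $\C(S)$ to be algebraically closed in $\C(V)$. It is then the field of all rational functions killed by $\F$. The closure in $V$ of a general fiber of $\varphi$ is called a \emph{general leaf}. We need the following two results.

\begin{thm}[\textup{\cite[Theorem 1.1]{CP}}]\label{CP}
Let $W$ be a smooth projective variety, $\alpha$ a movable class on $W$, and $\F \subset T_W$ a saturated subsheaf closed under the Lie bracket. If every nonzero torsion-free quotient of $\F$ has positive $\alpha$-degree, then $\F$ is algebraically integrable.
\end{thm}

\begin{thm}[\textup{\cite{Se}}]\label{seidenberg}
Every derivation of a Noetherian domain containing $\Q$ maps the integral closure of the domain into itself.
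\end{thm}

\subsection{Sylvester sequences}\label{sylvester}
From now on we fix an integer $r \ge 1$, and define
$$u_0=r, \qquad u_k=u_{k-1}(u_{k-1}+1), \qquad b_k=\frac{1}{u_{k-1}+1} \qquad (k \ge 1).$$
The sequence of the introduction is the case $r=1$. Since $b_k=1/u_{k-1}-1/u_k=u_{k-1}/u_k$, we have
\begin{equation}\label{identities}
b_1+ \dots +b_k=\frac{1}{r}-\frac{1}{u_k}, \qquad b_1 \cdots b_k=\frac{r}{u_k}.
\end{equation}
The integers $u_k+1$ are pairwise coprime. The next inequality is the one used by Soundararajan \cite{So} for sums of unit fractions.

\begin{lem}\label{majorization}
Let $w_1 \ge \dots \ge w_k$ be real numbers and $x_1, \dots, x_k$ positive real numbers. If $\sum_{i=j}^k w_i \ge \sum_{i=j}^k x_i$ for all $1 \le j \le k$, then $w_k>0$ and $w_1 \cdots w_k \ge x_1 \cdots x_k$.
\end{lem}
\begin{proof}
We have $w_k \ge x_k>0$. With the convention $1/w_0=0$, summation by parts gives
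$$\sum_{i=1}^k \log \frac{x_i}{w_i} \le \sum_{i=1}^k \frac{x_i-w_i}{w_i}=\sum_{j=1}^k\Bigl(\frac{1}{w_j}-\frac{1}{w_{j-1}}\Bigr)\sum_{i=j}^k(x_i-w_i) \le 0. \qedhere$$
\end{proof}

\section{Foliations on a projective cone}
Throughout this section, $V$, $D$, $L=ND$, $d$ and $a$ are as in Lemma \ref{cone}. Note that $V$ is klt. We put $c=a/N$, and fix a rational $d$-form $\omega$ with $\Div \omega=-(a+1)D$. Let
$$\T=T_V(-\log D)$$
be the reflexive sheaf of vector fields tangent to $D$. Its first Chern class is $aD=cL$. Let $\M$ be the set of movable classes $\alpha$ with $L \cdot \alpha=1$. It is nonempty and convex, and it is compact because $L$ is big on $\widehat{V}$.

\begin{dfn}
An \emph{algebraic foliation} is a nonzero saturated subsheaf $\F \subset \T$ that is algebraically integrable. If $\F$ has rank $k$ and $Z$ is a general leaf, we put
$$v(\F)=L^k \cdot Z \in \Z_{>0}.$$
We write $K_{\F}$ for a Weil divisor with $\O_V(K_{\F}) \cong (\det \F)^{\vee}$.
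\end{dfn}

The case $\F=\T$ is allowed, and then $Z=V$. Our first result bounds $v(\F)$ by means of differential operators. Arguments of this kind were used by Ran and Clemens \cite{RC} to bound anticanonical degrees, and along leaves by Bost \cite{Bo} and by Bogomolov and McQuillan \cite{BM}. To get the exact constant, we compare the total degrees in a generalized Wronskian.

\begin{prop}\label{degree}
Let $\alpha \in \M$, and let $w_1 \ge \dots \ge w_d$ be the list of slopes of the Harder--Narasimhan filtration of $\T$. Let $\F$ be a member of this filtration, of rank $k \ge 1$, and assume that $w_k>0$. Then $\F$ is an algebraic foliation and
$$v(\F) \le \frac{1}{w_1 \cdots w_k}.$$
\end{prop}
\begin{proof}
If $k<d$, the Lie bracket induces an $\O_V$-linear map $\F \otimes \F \to \T/\F$. It is zero by Proposition \ref{GKP}, since $2w_k>w_{k+1}$. So $\F$ is closed under the bracket. On a resolution $\pi\colon W \to \widehat{V}$, the functional $E \mapsto \pi_*E \cdot \alpha$ is a movable class. Let $\F_W \subset T_W$ be the saturated subsheaf that agrees with $\F$ generically. Away from the exceptional divisors, $\F$ maps generically onto every torsion-free quotient of $\F_W$. Hence every such quotient has slope at least $w_k>0$, and $\F$ is algebraically integrable by Theorem \ref{CP}. Let $V \dashrightarrow S$ be the corresponding map and put $v=v(\F)$.

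We regard the spaces $H^0(V,lL)$, $l \ge 0$, as an increasing sequence of subspaces of $\C(V)$. For large $l$, the $\C(S)$-span of $H^0(V,lL)$ is the space of sections of $lL$ on the generic leaf. So it has dimension $vl^k/k!+O(l^{k-1})$. We can therefore choose functions $h_1,h_2, \dots$, linearly independent over $\C(S)$, such that
\begin{equation}\label{lj}
h_j \in H^0(V,l_jL), \qquad l_j=(1+o(1))\,(k!\,j/v)^{1/k} \quad (j \to \infty).
\end{equation}

Fix $\rho \ge 1$. We work on the open set where $V$ and $D$ are smooth and the members of the Harder--Narasimhan filtration are subbundles. Consider the bundle $\A=\bigoplus_{j=1}^{\rho}\O(l_jL)$ and its section $h=(h_1, \dots, h_\rho)$. Vector fields tangent to $D$ do not increase pole orders along $D$, so local sections of $\F$ act on $\A$ componentwise. For $m \ge 0$, let $\A_m \subset \A$ be the saturation of the subsheaf generated by all $\xi_1 \cdots \xi_i h$, where $0 \le i \le m$ and the $\xi$'s are local sections of $\F$. Put $\A_{-1}=0$.

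We have $\A_m=\A$ for large $m$. Otherwise there would be a nonzero vector in $\C(V)^{\rho}$ orthogonal to every $\A_m$. The space of such vectors is stable under differentiation along $\F$. Choose one with the fewest nonzero entries, and scale it so that one entry is $1$. Its derivatives must vanish, so its entries lie in $\C(S)$. As it is orthogonal to $h$, this contradicts the independence of the $h_j$.

The class of $\xi_1 \cdots \xi_m h$ modulo $\A_{m-1}$ is $\O$-multilinear and symmetric in $\xi_1, \dots, \xi_m$. Hence it defines a generically surjective map
$$\Sym^m \F \longrightarrow \A_m/\A_{m-1}.$$
By Proposition \ref{GKP}, $\Sym^m\F$ has a filtration with semistable quotients, whose list of slopes consists of the numbers $w \cdot y=\sum_{i=1}^k w_iy_i$ for $y \in \Z_{\ge 0}^k$ with $\sum y_i=m$. Applying Remark \ref{list} (2) for each $m$, we see that $\deg_\alpha\A$ is at least the sum of $w \cdot y$ over $\rho$ distinct points $y \in \Z_{\ge 0}^k$. Let $\lambda_1 \le \lambda_2 \le \cdots$ be all the numbers $w \cdot y$, with multiplicity. Then
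$$l_1+ \dots +l_\rho=\deg_\alpha \A \ge \lambda_1+ \dots +\lambda_\rho.$$
Counting lattice points in a simplex gives $\lambda_j=(1+o(1))(k!\,j\,w_1 \cdots w_k)^{1/k}$. We let $\rho \to \infty$ and compare with (\ref{lj}) to obtain $1/v \ge w_1 \cdots w_k$.
\end{proof}

Next we look at the boundary of a leaf. Let $Z$ be a general leaf of an algebraic foliation $\F$ of rank $k$, and let $\nu\colon \overline{Z} \to V$ be its normalization. For a prime divisor $G \subset \overline{Z}$, denote by $T_G$ the coefficient of $G$ in the effective Cartier divisor $\nu^*L$, and put $\delta_G=\min\{1,T_G\}$. Since $\nu^*L$ is ample and Cartier, the equality $v(\F)=\sum_G T_G\,(\nu^*L)^{k-1} \cdot G$ implies that
\begin{equation}\label{TG}
T_G \le v(\F) \quad \text{for every prime divisor } G \subset \overline{Z}.
\end{equation}
This argument does not apply to exceptional divisors over $\overline{Z}$. For this reason, the rest of the section uses only conditions in codimension one on $\overline{Z}$.

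\begin{lem}\label{form}
Let $\F$ be an algebraic foliation of rank $k$. Assume either that $c<1/r$, or that $c=1/r$ and $v(\F)<N$. Put
$$\gamma(\F)=\frac{1}{r}\Bigl(1-\frac{1}{v(\F)}\Bigr).$$
Let $Z$ be the leaf through a general point $p \in V$. Then there is a rational $k$-form $\omega_Z$ on $\overline{Z}$, regular and nonzero at $p$, such that
$$\ord_G \omega_Z+\delta_G \ge -\gamma(\F)\,T_G$$
for every prime divisor $G \subset \overline{Z}$.
\end{lem}
\begin{proof}
Take a log resolution $\pi\colon W \to V$ of $(V,D)$ on which $\F$ is induced by a morphism $\varphi\colon W \to S$. Let $\Sigma$ be the union of $\pi^{-1}(D)$ and the exceptional divisors. As $p$ is general, the fiber $W_s$ through $p$ is smooth, irreducible and transversal to $\Sigma$, and $p \notin \Sigma$. Let $\omega_Z$ be the form on $W_s$ obtained by dividing $\pi^*\omega$ by the pull-back of a generator of the canonical sheaf of $S$ at $s$. Its divisor is the restriction of $\Div(\pi^*\omega)$, which is supported on $\Sigma$.

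The morphism $W_s \to \overline{Z}$ is birational, so we may regard $G$ as a divisor on $W_s$. If $G \not\subset \Sigma$, both sides of the inequality are zero. Otherwise $G$ lies in exactly one component $E$ of $\Sigma$. Then $T_G=\ord_E(\pi^*L)$ and $\ord_G\omega_Z=\ord_E(\pi^*\omega)$. From $\Div\omega+D=-cL$ we get
$$\ord_G\omega_Z+1=A_{V,D}(E)-cT_G.$$
Since $(V,D)$ is plt, $A_{V,D}(E) \ge 0$, with equality only if $E$ is the strict transform of $D$.

If $T_G=0$, then $\ord_G\omega_Z>-1$, and so $\ord_G\omega_Z \ge 0$. Suppose that $T_G>0$, and consider
$$\ord_G\omega_Z+1+\frac{T_G}{r}=A_{V,D}(E)+\Bigl(\frac{1}{r}-c\Bigr)T_G.$$
The right side is positive if $c<1/r$. It is also positive if $c=1/r$: in that case $T_G \le v(\F)<N$ by (\ref{TG}), so $E$ is not the strict transform of $D$. The left side lies in $\frac{1}{r}\Z$. Therefore it is at least $1/r$, which is at least $T_G/(r\,v(\F))$ by (\ref{TG}). This is the required inequality.
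\end{proof}

Near the generic point of $Z$, the sheaf $\F$ restricts to the tangent bundle of $Z$. Hence a local section $\theta$ of $\O_V(eK_{\F})$ restricts to a rational $e$-canonical form $\theta|_Z$. The following lemma is a logarithmic version of the lifting of Pfaff fields to normalizations (cf. \cite[Proposition 4.5]{ADK}, \cite{AD}). It does not require $K_{\F}$ to be $\Q$-Cartier.

\begin{lem}\label{pfaff}
For an algebraic foliation $\F$, there is an integer $e_0>0$ with the following property. Let $Z$ be a general leaf, $G \subset \overline{Z}$ a prime divisor and $e$ a positive multiple of $e_0$. Then there is a section $\theta$ of $\O_V(eK_{\F})$ near the generic point of $\nu(G)$ such that $\theta|_Z \neq 0$ and
$$\ord_G(\theta|_Z) \le -e\delta_G.$$
\end{lem}
\begin{proof}
Since $V$ is klt, the $\O_V$-algebra $\bigoplus_{e \ge 0}\O_V(eK_{\F})$ is finitely generated by \cite{BCHM}. Its relative $\Proj$ is a small birational morphism $V' \to V$ from a normal variety \cite[Lemma 6.2]{KM}. Choose $e_0$ such that $\O_{V'}(e_0K_{\F})$ is invertible and is generated by local sections of $\O_V(e_0K_{\F})$. By taking powers of $\theta$, we may assume that $e=e_0$.

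The map $\overline{Z} \dashrightarrow V'$ is defined at the generic point of $G$. Choose $\theta$ so that it generates $\O_{V'}(eK_{\F})$ on an affine neighborhood $U$ of the image of this point. After shrinking $U$, let $f$ be an equation of the pull-back of $L$ on $U$. Let $\eta_0$ be a nonzero rational section of $\det\F$, and put $g=\theta(\eta_0^{e})$. The divisor of $g$ on $U$ is divisible by $e$. Hence the normalization $\widetilde{U}$ of $U$ in $\C(V)(g^{1/e})$ is \'etale over $U$ in codimension one, and so over the smooth locus of $U$. The $k$-vector field $\eta=g^{-1/e}\eta_0$, where $k=\rk\F$, generates the pull-back of $\det\F$ in codimension one and satisfies $\theta(\eta^e)=1$.

Let $\widetilde{Z} \subset \widetilde{U}$ be an irreducible subvariety lying over the strict transform of $Z$, and let $\widetilde{G}$ be a prime divisor over $G$ on the normalization of $\widetilde{Z}$. Normalization is finite, so there are regular functions $y_2, \dots, y_k$ on $\widetilde{U}$ that restrict to a transcendence basis of $\C(\widetilde{G})$. Together with a uniformizer $x$ of $\widetilde{G}$, they form local coordinates at a general point of $\widetilde{G}$. Define a derivation by
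$$\partial h=\eta(dh \wedge dy_2 \wedge \dots \wedge dy_k).$$
In codimension one on $\widetilde{U}$, the field $\eta$ is a wedge product of regular vector fields tangent to $\{f=0\}$. Since $\widetilde{U}$ is normal, $\partial$ maps $\O(\widetilde{U})$ into itself and $\partial f/f \in \O(\widetilde{U})$. Moreover $\partial$ preserves the ideal of $\widetilde{Z}$, because it is tangent to $\widetilde{Z}$ at a general point.

By Theorem \ref{seidenberg}, $\partial$ preserves the valuation ring of $\widetilde{G}$. In particular $\ord_{\widetilde{G}}\partial x \ge 0$. If $\delta_G=1$, then $f=\epsilon x^m$ in this ring, where $\epsilon$ is a unit and $m>0$. In this case $m\,\partial x/x=\partial f/f-\partial\epsilon/\epsilon$ is regular. So in both cases $\ord_{\widetilde{G}}\partial x \ge \delta_G$.

The pull-back of $\theta|_Z$ is $(\partial x)^{-e}(dx \wedge dy_2 \wedge \dots \wedge dy_k)^e$. If $m'$ is the ramification index of $\widetilde{G}$ over $G$, the ramification formula gives
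$$m'\bigl(\ord_G(\theta|_Z)+e\bigr)=e\bigl(1-\ord_{\widetilde{G}}\partial x\bigr) \le e(1-\delta_G).$$
As $m' \ge 1$ and $1-\delta_G \ge 0$, the assertion follows.
\end{proof}

We now come to the key proposition.

\begin{prop}\label{flag}
Let $\F_1 \subsetneq \dots \subsetneq \F_s$ be algebraic foliations. Assume either that $c<1/r$, or that $c=1/r$ and $v(\F_i)<N$ for all $i$. Then there is a class $\beta \in \M$ such that
$$\deg_\beta \F_i \le \frac{1}{r}\Bigl(1-\frac{1}{v(\F_i)}\Bigr) \quad \text{for all } i=1, \dots, s.$$
\end{prop}
\begin{proof}
Write $\gamma_i=\gamma(\F_i)$ for the right side.

\begin{cl}
Let $e_1, \dots, e_s$ be sufficiently divisible positive integers, and let $m$ be an integer. If $H^0(V,-\sum_i e_iK_{\F_i}-mL) \ne 0$, then $m \le \sum_i e_i\gamma_i$.
\end{cl}
\begin{proof}[Proof of Claim]
We assume that $e_i\gamma_i \in \Z$ and that Lemma \ref{pfaff} applies to $\F_i$ with $e=e_i$. Put
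$$\LL_i=\O_V(e_iK_{\F_i}), \qquad m_j=m-\sum_{i>j}e_i\gamma_i \quad (0 \le j \le s).$$
A nonzero section as in the claim gives a nonzero homomorphism
$$\xi\colon \LL_1 \otimes \dots \otimes \LL_s \to \O_V(-mL).$$
Take a general point $p \in V$. Let $Z_j$ be the leaf of $\F_j$ through $p$, with normalization $\nu_j\colon \overline{Z}_j \to V$. We have $Z_1 \subset \dots \subset Z_s$. Each $Z_j$ is smooth at $p$, so these inclusions lift to morphisms $\overline{Z}_{j-1} \to \overline{Z}_j$.

By descending induction on $j$, we construct homomorphisms
$$\xi_j\colon \nu_j^*(\LL_1 \otimes \dots \otimes \LL_j) \to \nu_j^*\O_V(-m_jL)$$
that are nonzero at $p$. We begin with $\xi_s=\nu_s^*\xi$. Given $\xi_j$, let $\omega_j$ be the form on $\overline{Z}_j$ provided by Lemma \ref{form}. Its power $\omega_j^{e_j}$ is a rational section of $\nu_j^*\LL_j$. So we can define a rational homomorphism
$$\xi_j'\colon \nu_j^*(\LL_1 \otimes \dots \otimes \LL_{j-1}) \dashrightarrow \nu_j^*\O_V(-m_{j-1}L), \qquad \xi'_j(\sigma)=\xi_j(\sigma \otimes \omega_j^{e_j}),$$
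where values are regarded as rational functions on $\overline{Z}_j$. It is regular and nonzero at $p$.

Let $G \subset \overline{Z}_j$ be a prime divisor, and let $\theta$ be a local section of $\LL_j$ as in Lemma \ref{pfaff}. The rational function $\phi=\omega_j^{e_j}/(\theta|_{Z_j})$ satisfies
$$\ord_G\phi \ge e_j(\ord_G\omega_j+\delta_G) \ge -e_j\gamma_jT_G.$$
Hence, for every section $\sigma$ defined at the generic point of $G$,
$$\ord_G\xi_j'(\sigma)=\ord_G\phi+\ord_G\xi_j(\sigma \otimes \nu_j^*\theta) \ge (m_j-e_j\gamma_j)T_G=m_{j-1}T_G.$$
Thus $\xi_j'$ is regular in codimension one. Since $\overline{Z}_j$ is normal and the target is invertible, $\xi_j'$ is regular everywhere. If $j>1$, we define $\xi_{j-1}$ as its pull-back to $\overline{Z}_{j-1}$.

At the last step, $\xi_1'$ is a nonzero section of $\nu_1^*\O_V(-m_0L)$. The variety $\overline{Z}_1$ is projective of positive dimension and $\nu_1^*L$ is ample, so $m_0 \le 0$.
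\end{proof}

Let $\Theta \subset N^1(\widehat{V})_{\R}$ be the convex hull of the classes $-K_{\F_i}-\gamma_iL$. Suppose that $\Theta$ contains a big class. The big cone is open, so $\sum_i t_i(-K_{\F_i}-\gamma_iL)-t_0L$ is big for some positive rational numbers $t_0, \dots, t_s$. A sufficiently divisible multiple of this divisor has a nonzero section, contrary to the claim.

Therefore $\Theta$ is disjoint from the big cone. By the separation theorem, there is a nonzero linear functional $\beta$ that is nonnegative on the big cone and nonpositive on $\Theta$. It is a movable class, and $L \cdot \beta>0$ because $L$ is big. After scaling, $\beta \in \M$, and $\deg_\beta\F_i=-K_{\F_i} \cdot \beta \le \gamma_i$.
\end{proof}

\section{The a-invariant of a Gorenstein graded ring}
We keep the notation $r$, $u_k$ and $b_k$ of subsection \ref{sylvester}.

\begin{thm}\label{main}
Let $R$ be a Gorenstein graded ring of dimension $d \ge 2$ with rational singularities. Write $\omega_R \cong R(-a)$, and let $N$ be a period of $R$.
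\begin{enumerate}
\item If $a/N<1/r$, then $a/N \le 1/r-1/u_d$.
\item If $a/N=1/r$, then $N \le u_{d-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
We use the notation of section $2$, and treat the two cases together. In case (2), we assume for a contradiction that $N>u_{d-1}$. Put $x_i=b_i$ for $i<d$. Put $x_d=b_d$ in case (1), and $x_d=1/u_{d-1}$ in case (2). In both cases $x_1 \ge \dots \ge x_d>0$. Write $\sigma_k=x_1+ \dots +x_k$ and $\sigma_0=0$. By (\ref{identities}), we have $\sigma_k=1/r-1/u_k$, except that $\sigma_d=1/r=c$ in case (2).

For $\alpha \in \M$, define
$$\tau(\alpha)=\sup\{\deg_\alpha\G-\sigma_{\rk\G} \mid 0 \ne \G \subset \T\}.$$
This is finite by Proposition \ref{GKP} and Remark \ref{list} (1). As a supremum of affine functions, $\tau$ is lower semicontinuous. Hence it attains its minimum $t$ on the compact set $\M$, say at $\alpha$. Let $w_1 \ge \dots \ge w_d$ be the Harder--Narasimhan slopes of $\T$ with respect to $\alpha$, and write $W_k=w_1+ \dots +w_k$ and $W_0=0$. Then
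\begin{equation}\label{polygon}
W_k \le \sigma_k+\max\{t,0\} \qquad (0 \le k \le d).
\end{equation}
Indeed, this holds when $k$ is the rank of a member of the filtration. Between two consecutive such ranks, $W_k$ is affine and $\sigma_k$ is concave in $k$.

\begin{cl}
$t \le 0$.
\end{cl}
\begin{proof}[Proof of Claim]
Suppose that $t>0$, and let $I$ be the set of all $k$ with $W_k=\sigma_k+t$. A subsheaf of rank $k$ has $\alpha$-degree at most $W_k$, so $I$ is nonempty. We have $0 \notin I$. In case (2) we also have $d \notin I$, because $W_d=c=\sigma_d$.

Let $k \in I$. By (\ref{polygon}),
$$\sum_{i=j}^k w_i \ge \sum_{i=j}^k x_i \qquad (1 \le j \le k),$$
and $w_{k+1} \le x_{k+1}$ if $k<d$. This implies $w_{k+1}<w_k$ whenever $k<d$. In fact $x_{k+1}<x_k$, except possibly in case (2) with $k=d-1$, and there $w_d=x_d-t<x_{d-1}$. So $k$ is the rank of a member $\F_k$ of the Harder--Narasimhan filtration. By Lemma \ref{majorization} and (\ref{identities}), $w_k>0$ and $w_1 \cdots w_k \ge r/u_k$. Proposition \ref{degree} shows that $\F_k$ is an algebraic foliation with
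$$v(\F_k) \le u_k/r.$$
In case (2), this is at most $u_{d-1}<N$. Hence Proposition \ref{flag} applies to the flag $(\F_k)_{k \in I}$. It gives a class $\beta \in \M$ such that
$$\deg_\beta\F_k \le \frac{1}{r}-\frac{1}{u_k}=\sigma_k \qquad (k \in I).$$

We show that moving $\alpha$ toward $\beta$ decreases $\tau$. Let $\G \subset \T$ be a nonzero subsheaf of rank $k$. If $k \in I$ and $\G \subset \F_k$, then $\deg_\alpha\G \le \sigma_k+t$ and $\deg_\beta\G \le \sigma_k$. If $k \in I$ and $\G \not\subset \F_k$, then $\G$ has nonzero image in the torsion-free sheaf $\T/\F_k$. So Remark \ref{list} (1) gives
$$\deg_\alpha\G \le W_{k-1}+w_{k+1}<\sigma_k+t.$$
If $k \notin I$, then $\deg_\alpha\G \le W_k<\sigma_k+t$. Thus there is a number $\kappa>0$, independent of $\G$, such that $\deg_\alpha\G \le \sigma_k+t-\kappa$ in the last two cases. For $0<\epsilon<1$, it follows that
$$\tau\bigl((1-\epsilon)\alpha+\epsilon\beta\bigr) \le \max\bigl\{(1-\epsilon)t,\ (1-\epsilon)(t-\kappa)+\epsilon\tau(\beta)\bigr\}.$$
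The right side is less than $t$ for small $\epsilon$, which contradicts the minimality of $t$.
\end{proof}

By the claim, $W_k \le \sigma_k$ for all $k$. In case (1), we get $c=W_d \le 1/r-1/u_d$, as required.

In case (2), we have $W_d=\sigma_d$, and hence $\sum_{i=j}^d w_i \ge \sum_{i=j}^d x_i$ for all $j$. By Lemma \ref{majorization}, $w_d>0$ and $w_1 \cdots w_d \ge r/u_{d-1}^2$. We apply Proposition \ref{degree} to $\F=\T$ and use Lemma \ref{cone} (2) to obtain
$$\frac{N^2}{r} \le L^d \le \frac{u_{d-1}^2}{r}.$$
This contradicts $N>u_{d-1}$.
\end{proof}

\begin{eg}
Both bounds are attained by gradings of $R=\C[X_1, \dots, X_d]$. Here $a=\sum_i \deg X_i$, and any common multiple of the degrees is a period.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item Let $N=u_d/r$ and $\deg X_i=Nb_i$ for all $i$. Then $a/N=1/r-1/u_d$.
\item Let $N=u_{d-1}$, $\deg X_i=Nb_i$ for $i<d$, and $\deg X_d=1$. Then $a/N=1/r$.
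\end{enumerate}
\end{eg}

\begin{rmk}
When $R$ is a polynomial ring and $r=1$, the number $L^d$ is the product of the integers $N/\deg X_i$. The final chain of inequalities in the proof then reduces to the one for partitions of $1$ into unit fractions in \cite{Ni}.
\end{rmk}

\section{Fano index and log canonical threshold}
We first deduce a statement for pairs.

\begin{thm}\label{pairs}
Let $(X,B)$ be a standard log Fano pair of dimension $n$.
\begin{enumerate}
\item Suppose that $-(K_X+B) \equiv cL$, where $L$ is a Cartier divisor and $0<c<1/r$. Then
$$c \le \frac{1}{r}-\frac{1}{u_{n+1}}.$$
\item Suppose that $r(K_X+B)$ is Cartier and that $-(K_X+B) \sim_{\Q} qH$, where $H$ is an orbifold divisor and $q$ is a positive integer. Then
$$q \le \frac{u_n}{r}.$$
\end{enumerate}
\end{thm}
\begin{proof}
We begin by explaining how to remove torsion. Let $P$ be an orbifold divisor with $lP=\Div g$ for some integer $l>0$, and let $\pi\colon X' \to X$ be the normalization of $X$ in $\C(X)(g^{1/l})$. Then $\pi^*P \sim 0$. The ramification indices of $\pi$ over $B_i$ divide $m_i$, and $\pi$ is unramified over all other prime divisors. Hence the formula $K_{X'}+B'=\pi^*(K_X+B)$ defines a standard log Fano pair $(X',B')$, by \cite[Proposition 5.20]{KM}. Orbifold divisors pull back to orbifold divisors, and Cartier divisors to Cartier divisors. So the hypotheses of (1) and (2) are preserved, and we may assume that any one given orbifold divisor $P \sim_{\Q} 0$ satisfies $P \sim 0$.

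(1) The number $c$ is rational. Write $c=a/N$ in lowest terms. The orbifold divisor $P=N(K_X+B)+aL$ is numerically trivial, and hence $P \sim_{\Q} 0$ by the base point free theorem. We may therefore assume that $P \sim 0$. Choose integers $x,y$ with $xN+ya=1$, and put $H=xL-y(K_X+B)$. Then
$$NH=L-yP \sim L, \qquad aH=-(K_X+B)+xP \sim -(K_X+B).$$
Lemma \ref{demazure} gives a graded ring of dimension $n+1$, to which we apply Theorem \ref{main} (1).

(2) We may assume that $K_X+B+qH \sim 0$. Then $rqH$ is Cartier. We apply Lemma \ref{demazure} with $a=q$ and $N=rq$, and Theorem \ref{main} (2) gives $rq \le u_n$.
\end{proof}

\begin{eg}\label{sharp}
Theorem \ref{pairs} is optimal for all $n$ and $r$.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item Let $X=\PP^n$ and $B=\sum_{i=1}^{n+1}(1-b_i)B_i$, where the $B_i$ are the coordinate hyperplanes. Then $-(K_X+B)$ has degree $1/r-1/u_{n+1}$.
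\item Put $q=u_n/r=\prod_{i=0}^{n-1}(u_i+1)$ and $X=\PP(qb_1, \dots, qb_n,1)$. This weighted projective space is well-formed. Let $B_0$ be the last coordinate hyperplane, $B=(1-1/r)B_0$ and $H=B_0/r$. By (\ref{identities}), $-(K_X+B) \sim qH$. Every weight divides $q$, so $-r(K_X+B) \sim qB_0$ is Cartier.
\end{enumerate}
\end{eg}

In the remainder of the paper we take $r=1$. We can now prove Wang's conjecture.

\begin{thm}\label{wang}
The largest Fano index of an $n$-dimensional complex Fano variety with Gorenstein canonical singularities is $u_n$.
\end{thm}
\begin{proof}
The upper bound is Theorem \ref{pairs} (2) with $B=0$. It is attained in Example \ref{sharp} (ii), since a Gorenstein toric variety has canonical singularities.
\end{proof}

\begin{rmk}
$(1)$ The same bound holds if $-K_X$ is only nef and big. Indeed, the anticanonical model is a Fano variety with Gorenstein canonical singularities, and the relation $-K_X \sim_{\Q} qH$ can be pushed forward to it.

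$(2)$ There is no bound for Gorenstein log canonical Fano varieties. The projective cone over an elliptic normal curve of degree $m$ is such a variety, and its Fano index is $m$.
\end{rmk}

Koll\'ar \cite{Ko1} conjectured that the largest log canonical threshold less than one in dimension $d$ is $1-1/u_d$, the threshold of $X_1^2+X_2^3+X_3^7+ \dots +X_d^{u_{d-1}+1}$. Theorem \ref{main} gives this bound for the following ideals, on singular as well as smooth ambient spaces.

\begin{prop}\label{lct}
Let $R$ be a Gorenstein graded ring of dimension $d \ge 2$ with rational singularities. Let $\a \subset R$ be an $R_+$-primary ideal generated by homogeneous elements of the same degree. If $\lct(\a)<1$, then $\lct(\a) \le 1-1/u_d$.
\end{prop}
\begin{proof}
Let $N$ be the degree of the generators, and write $\omega_R \cong R(-a)$. At every point other than the vertex, some generator does not vanish, so $N$ is a period. Let $f\colon Y \to \Spec R$ be the blow-up of the filtration by degree, with exceptional divisor $E$. It is the quotient of $(\Spec R \setminus \{R_+\}) \times \mathbb{A}^1$ by $\C^*$, acting with weight $-1$ on the second factor. As in the proof of Lemma \ref{cone}, the pair $(Y,E)$ is plt. Moreover,
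$$K_Y+E=f^*K_{\Spec R}+aE, \qquad \a\O_Y=\O_Y(-NE).$$
Hence $\lct(\a)=a/N$, and we apply Theorem \ref{main} (1).
\end{proof}

\begin{rmk}
For an arbitrary ideal, a divisor computing the log canonical threshold leads to a polarization that need not be Cartier. The inequality (\ref{TG}) is then not available, and our argument does not prove Koll\'ar's conjecture in that generality.
\end{rmk}

\end{document}
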